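\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Maximizing the diameter of a Ramanujan graph of given valency and order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lubotzky, Phillips and Sarnak proved that a $k$-regular Ramanujan graph on $n$ vertices has diameter at most $2\log_{k-1}n+O(1)$, and Sardari gave families whose diameter is at least $\frac43\log_{k-1}n-O(1)$. We show that for every $k\geq3$ the upper bound is attained, up to an absolute additive constant, by bipartite Ramanujan graphs. We also show that the non-backtracking random walk has a bounded cutoff window on every Ramanujan graph, with no assumption on the girth.
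\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. Let $G$ be a connected $k$-regular graph on $n$ vertices, where $k\geq3$, with adjacency matrix $A$ and eigenvalues $k=\lambda_1>\lambda_2\geq\dots\geq\lambda_n$. Throughout, we write
\[
q=k-1,\qquad \rho=2\sqrt{q}.
\]
The eigenvalues other than $\pm k$ are called nontrivial, and $G$ is a Ramanujan graph if they all lie in $[-\rho,\rho]$. As in \cite{LPS,MSS}, a Ramanujan graph may be bipartite.

We study the largest diameter $D(k,n)$ of a $k$-regular Ramanujan graph with at most $n$ vertices. By the Moore bound, every $k$-regular graph on $n$ vertices has diameter at least $\log_qn-O(1)$, and a random one has diameter $(1+o(1))\log_qn$ \cite{BF}. Lubotzky, Phillips and Sarnak \cite{LPS} proved in 1988 that $D(k,n)\leq2\log_qn+O(1)$. Bounds of this kind for arbitrary eigenvalues were given by Chung \cite{Ch}, by Chung, Faber and Manteuffel \cite{CFM}, and by van Dam and Haemers \cite{DH}.

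The question is whether the factor $2$ is needed. Lubetzky and Peres \cite{LP} and Sardari \cite{S} showed that almost all pairs of vertices in a Ramanujan graph are at distance $(1+o(1))\log_qn$. Sardari also showed that some of the graphs of \cite{LPS} have diameter at least $\frac43\log_qn-O(1)$. We know of no earlier family of Ramanujan graphs for which a constant larger than $\frac43$ has been proved.

In this paper, we show that the correct constant is $2$ for every valency. More precisely, for all $k\geq3$ and $n\geq4k$,
\begin{equation}\label{eq:main}
2\log_q(n/8)<D(k,n)<2\log_qn+2 .
\end{equation}
For $k\geq12$, each graph that we construct has the largest diameter among all Ramanujan graphs of its valency with at most as many vertices. These graphs are bipartite. For non-bipartite graphs we reach the constant $2$ only after replacing $\rho$ by $\rho+\varepsilon$.

We also consider the non-backtracking random walk. Lubetzky and Peres \cite{LP} proved that on Ramanujan graphs it has cutoff at time $\log_qn$, with a window of length $O(\log\log n)$. A bounded window was obtained by Lubetzky and Sly \cite{LS} for random regular graphs, and by Nestoridi and Sarnak \cite{NS} for Ramanujan graphs of logarithmic girth. We prove that the window is bounded for all Ramanujan graphs. Table~\ref{tab:summary} compares our results with the earlier ones.

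\begin{table}[ht]\small
\centering
\caption{Summary of the results, up to additive constants}\label{tab:summary}
\begin{tabular}{|l|c|c|c|}
\hline
Quantity & Earlier work & This paper & Ref.\\
\hline
Largest diameter & between $\frac43\log_qn$ (some $k$) & $2\log_qn$ (all $k$) & Cor.~\ref{cor:main}\\
 & and $2\log_qn$ & & \\
\hline
Cutoff window & $O(\log\log n)$ in general, & $O(1)$ & Thm.~\ref{thm:cutoff}\\
 & $O(1)$ for logarithmic girth & & \\
\hline
\end{tabular}
\end{table}

Section~\ref{sec:lp} draws on the work of Cioab\u{a}, Koolen, Nozaki and Vermette \cite{CKNV} on the largest order of a regular graph with given second eigenvalue. Following Nozaki \cite{N}, they compare the values of a polynomial on the spectrum with its expansion in the polynomials that count non-backtracking walks. Their extremal graphs are Moore trees closed up according to a tridiagonal quotient matrix $T(k,t,c)$. We apply the comparison to single entries and columns of a matrix instead of its trace. This gives our upper bounds. For the lower bound in \eqref{eq:main}, we construct graphs using the covering theorem of Hall, Puder and Sawin \cite{HPS}. These graphs have the quotient matrix $T(k,t,k)$, with two roots instead of one. Small graphs built from two Moore trees were found by computer by Exoo, Kolokolnikov, Janssen and Salamon \cite{EKJS}, in their study of the largest spectral gap for a given diameter.

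\section{Linear programming bounds}\label{sec:lp}

This section adapts the method of \cite{CKNV,N} to distances. Define
\[
F_0=1,\quad F_1=z,\quad F_2=z^2-k,\quad F_i=zF_{i-1}-qF_{i-2}\quad(i\geq3).
\]
The entry $F_i(A)_{xy}$ is the number of non-backtracking walks of length $i$ from $x$ to $y$. Hence $F_i(A)$ is a nonnegative matrix with column sums $F_i(k)$, and its diagonal is zero for $i=1,2$. We denote the Chebyshev polynomials by $T_j$ and $U_j$, so that $T_j(\cos\theta)=\cos j\theta$ and $U_j(\cos\theta)=\sin((j+1)\theta)/\sin\theta$. Note that
\begin{equation}\label{eq:cheb}
T_j(k/\rho)=\tfrac12\big(q^{j/2}+q^{-j/2}\big)>\tfrac12q^{j/2}.
\end{equation}

Put $N=n/2$ if $G$ is bipartite, and $N=n$ otherwise. Let $x$ be a vertex and $t$ an integer. If $G$ is bipartite, let $\pi_{x,t}$ be the uniform probability vector on the $N$ vertices whose distance from $x$ has the parity of $t$. Otherwise, let it be the uniform probability vector on all vertices. A polynomial $f$ has parity $t$ if $f(-z)=(-1)^tf(z)$.

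Let $\psi_1,\dots,\psi_n$ be orthonormal eigenvectors of $A$ for $\lambda_1,\dots,\lambda_n$, let $I$ be the set of indices of the nontrivial eigenvalues, and let $e_x$ be the unit vector at $x$. Separating the eigenvalues $\pm k$, we get
\begin{equation}\label{eq:spec}
f(A)e_x-f(k)\pi_{x,t}=\sum_{i\in I}f(\lambda_i)\psi_i(x)\psi_i
\end{equation}
for every polynomial $f$, provided that $f$ has parity $t$ when $G$ is bipartite. The Euclidean norm of this vector is at most $\max_{i\in I}|f(\lambda_i)|$.

\begin{theorem}\label{thm:lp}
Let $G$ be a connected $k$-regular graph of diameter at least $D$ whose nontrivial eigenvalues lie in $[-\lambda,\lambda]$. Let $f$ be a polynomial of degree less than $D$, of parity $D$ if $G$ is bipartite. Suppose that $g=\sum_{i\geq0}g_iF_i$ is a polynomial such that $|f|\leq g$ on $[-\lambda,\lambda]$, $g(\pm k)\geq0$, and $g_i\leq0$ for $i\geq3$. Then
\[
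f(k)\leq g_0N .
\]
\end{theorem}
\begin{proof}
Take vertices $x,y$ at distance exactly $D$. Then $f(A)_{xy}=0$ and $\pi_{x,D}(y)=1/N$. The $y$-coordinate of \eqref{eq:spec} gives
\[
\frac{f(k)}{N}\leq\sum_{i\in I}g(\lambda_i)\frac{\psi_i(x)^2+\psi_i(y)^2}{2}\leq\frac{g(A)_{xx}+g(A)_{yy}}{2}\leq g_0 .
\]
The second inequality uses $g(\pm k)\geq0$. The third holds because the diagonal of $F_i(A)$ is zero for $i=1,2$ and nonnegative for $i\geq3$.
\end{proof}

The choice $f=T_j(z/\lambda)$, $g=1$ recovers the Chebyshev bound behind \cite{CFM,DH,LPS}. For Ramanujan graphs, a quadratic $g$ improves the resulting bound on $n$ by a factor of about $\frac43$.

\begin{theorem}\label{thm:upper}
A $k$-regular Ramanujan graph of diameter at least $D\geq4$ has
\[
n>\frac{2q+2}{3q+2}\,\min(2,\sqrt q)\,q^{D/2-1}>q^{D/2-1}
\]
vertices.
\end{theorem}
\begin{proof}
Let $j=D-2$ if the graph is bipartite, and $j=D-1$ otherwise. Put
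\[
f(z)=\big(T_j+T_{j-2}+\tfrac14T_{|j-4|}\big)(z/\rho),\qquad
g(z)=\frac14+\frac{z^2}{2q}=\frac{3q+2}{4q}+\frac{F_2(z)}{2q}.
\]
Since $j\geq2$, the polynomial $f$ has degree $j$ and parity $j$. For $z=\rho\cos\theta$,
\[
|f(z)|=\Big|\operatorname{Re}\Big(e^{\mathrm{i}j\theta}\big(1+\tfrac12e^{-2\mathrm{i}\theta}\big)^2\Big)\Big|\leq\tfrac54+\cos2\theta=g(z).
\]
By \eqref{eq:cheb}, $f(k)>\frac12q^{j/2}(1+1/q)$. Theorem~\ref{thm:lp} now gives $N>\frac{2q+2}{3q+2}q^{j/2}$, which implies the first inequality. The coefficient of $q^{D/2-1}$ equals $\frac34\sqrt2>1$ for $q=2$, and it exceeds $\frac23\sqrt3>1$ for $q\geq3$.
\end{proof}

The second form of the method controls a whole column. It will be used in Section~\ref{sec:walk}.

\begin{theorem}\label{thm:lp1}
Let $G$ be a $k$-regular Ramanujan graph. Let $p$ and $f$ be polynomials of parity $t$ such that $p-f$ is a nonnegative combination of the $F_i$. Then, for every vertex $x$,
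\[
\|p(A)e_x-p(k)\pi_{x,t}\|_1\leq\sqrt N\max_{|z|\leq\rho}|f(z)|+2\big(p(k)-f(k)\big).
\]
\end{theorem}
\begin{proof}
The vector $f(A)e_x-f(k)\pi_{x,t}$ is supported on at most $N$ vertices. By \eqref{eq:spec} and the Cauchy--Schwarz inequality, its $1$-norm is at most the first term. The vectors $(p-f)(A)e_x$ and $(p-f)(k)\pi_{x,t}$ are both nonnegative with sum $p(k)-f(k)$, which accounts for the second term.
\end{proof}

\section{Ramanujan graphs of large diameter}\label{sec:main}

In this section, we prove the following theorem and deduce \eqref{eq:main}.

\begin{theorem}\label{thm:main}
For all integers $k\geq3$ and $r\geq1$, there is a bipartite $k$-regular Ramanujan graph $G_r$ with $4(1+q+\dots+q^r)$ vertices and diameter at least $2r+2$.
\end{theorem}

An $\ell$-cover of a graph $H$ is obtained by replacing each vertex with a set of $\ell$ vertices, called its fiber, and each edge with a perfect matching between the corresponding fibers. Towers of covers were proposed as a source of Ramanujan graphs by Bilu and Linial \cite{BL}. The case $\ell=2$ of the next theorem is due to Marcus, Spielman and Srivastava \cite{MSS}.

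\begin{theorem}[Hall, Puder and Sawin \cite{HPS}]\label{thm:hps}
Let $H$ be a graph of maximum degree at most $k$, and let $\ell\geq2$. Then $H$ has an $\ell$-cover whose adjacency matrix $\widehat A$ satisfies $\langle f,\widehat Af\rangle\leq\rho\|f\|^2$ for every real function $f$ with sum zero on each fiber.
\end{theorem}

In \cite{HPS} this is proved for every connected loopless graph, regular or not, with $\rho$ replaced by the spectral radius of its universal cover. Here that cover is a subtree of the $k$-regular tree, so its spectral radius is at most $\rho$. A disconnected graph is treated one component at a time.

We construct graphs $H_1,H_2,\dots$ by alternately taking a cover and adding vertices. Each vertex of $H_j$ has a \emph{level} in $\{0,\dots,j\}$, and each vertex of positive level has a \emph{sign}. We write $Z_j$ for the set of vertices of level $j$ in $H_j$. The following properties will hold.
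\begin{enumerate}
\item[(a)] Every edge joins consecutive levels. If both levels are positive, then its ends have the same sign.
\item[(b)] The set $Z_j$ has $k$ vertices of each sign. Its vertices have degree $q$, and all other vertices of $H_j$ have degree $k$.
\end{enumerate}

The least power of $2$ that is at least $k$ is at most $2q$. Let $S$ be a $k\times q$ submatrix of a Hadamard matrix of that order. Then $S$ has entries $\pm1$ and operator norm at most $\sqrt{2q}$. The graph $H_1$ has the vertices $\{1,\dots,k\}\times\{\pm1\}$ at level $1$ and a disjoint set of vertices $\{1,\dots,q\}\times\{\pm1\}$ at level $0$. The vertex $(i,a)$ at level $1$ has sign $a$, and it is adjacent to the vertex $(i',b)$ at level $0$ if $ab=S_{ii'}$.

Given $H_j$, take a $q$-cover of it as in Theorem~\ref{thm:hps}. Each vertex of the cover keeps the level and the sign of the vertex it replaces. For each $w\in Z_j$, add a vertex $w'$ of level $j+1$ with the sign of $w$, and join it to the $q$ vertices in the fiber of $w$. The result is $H_{j+1}$. Properties (a) and (b) hold for $H_1$ and pass from $H_j$ to $H_{j+1}$.

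Let $A_j$ be the adjacency matrix of $H_j$, and define the quadratic form
\[
Q_j(f)=\rho\|f\|^2-\langle f,A_jf\rangle-\sqrt q\sum_{w\in Z_j}f(w)^2 .
\]
The last term leaves room for all the levels that are still to be added.

\begin{lemma}\label{lem:form}
For every $j\geq1$, the form $Q_j$ is nonnegative on a subspace of codimension one.
\end{lemma}
\begin{proof}
Let $B$ be the $2k\times2q$ biadjacency matrix of $H_1$. On functions that are even in the second coordinate, $B$ acts as the $k\times q$ all-ones matrix. On odd functions it acts as $S$. Hence all singular values of $B$ but one are at most $\sqrt{2q}$. The matrix of $Q_1$ is $\rho$ times the identity minus
\[
\begin{pmatrix}\sqrt q\,\mathrm{Id}&B\\B^{\mathsf T}&0\end{pmatrix}.
\]
The eigenvalues of the latter matrix are $\sqrt q$, twice, and the numbers $\frac12\big(\sqrt q\pm\sqrt{q+4\sigma^2}\big)$, where $\sigma$ runs over the $2q$ singular values of $B$. If $\sigma^2\leq2q$, then both of these numbers are at most $\rho$. Thus at most one eigenvalue exceeds $\rho$, which proves the case $j=1$.

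For the inductive step, let $\mathcal N$ be the space of functions on $H_{j+1}$ that vanish on $Z_{j+1}$ and have sum zero on each fiber. The neighborhood of each $w'\in Z_{j+1}$ is a fiber, so $A_{j+1}f$ vanishes on $Z_{j+1}$ for $f\in\mathcal N$. On the remaining vertices, $A_{j+1}f$ agrees with $\widehat Af$, which has sum zero on each fiber. Therefore $\mathcal N$ is invariant under the matrix of $Q_{j+1}$, and $Q_{j+1}$ is the direct sum of its restrictions to $\mathcal N$ and $\mathcal N^\perp$. By Theorem~\ref{thm:hps}, it is nonnegative on $\mathcal N$.

A function $f\in\mathcal N^\perp$ is constant on each fiber. Write $g(w)/\sqrt q$ for its value on the fiber of $w\in V(H_j)$, and put $h(w)=f(w')$ for $w\in Z_j$. Then
\[
\|f\|^2=\|g\|^2+\|h\|^2,\qquad
\langle f,A_{j+1}f\rangle=\langle g,A_jg\rangle+2\sqrt q\sum_{w\in Z_j}g(w)h(w).
\]
Since $\rho=2\sqrt q$, it follows that
\[
Q_{j+1}(f)=Q_j(g)+\sqrt q\sum_{w\in Z_j}\big(g(w)-h(w)\big)^2 .
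\]
By induction, one linear condition on $g$ makes this nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add to $H_r$ two vertices $u_+$ and $u_-$ of level $r+1$, with signs $+1$ and $-1$. Join each of them to the $k$ vertices of $Z_r$ with the same sign. The resulting graph $G_r$ is simple and $k$-regular. It satisfies (a), so it is bipartite. It has $2q^r$ vertices at level $0$ and $2kq^{r-j}$ vertices at level $j$ for $1\leq j\leq r$. Its order is therefore
\[
2q^r+2(q+1)(1+q+\dots+q^{r-1})+2=4(1+q+\dots+q^r).
\]
By (a), every path from $u_+$ to $u_-$ visits level $0$, so it has length at least $2r+2$.

Let $f$ be a function on $G_r$, and let $g$ be its restriction to $H_r$. To each edge $wu_\pm$ with $w\in Z_r$, apply the inequality $2f(w)f(u_\pm)\leq\sqrt qf(w)^2+f(u_\pm)^2/\sqrt q$. We obtain
\[
\rho\|f\|^2-\langle f,Af\rangle\geq Q_r(g)+\Big(\rho-\frac{k}{\sqrt q}\Big)\big(f(u_+)^2+f(u_-)^2\big)\geq Q_r(g),
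\]
because $k\leq2q$. By Lemma~\ref{lem:form} and the Courant--Fischer theorem, $\lambda_2(G_r)\leq\rho<k$. Thus $G_r$ is connected. Its spectrum is symmetric about $0$, so it is a Ramanujan graph.
\end{proof}

\begin{remark}
Read from the top, the levels of $G_r$ form an equitable partition. Its quotient matrix has zero diagonal, upper diagonal $(k,q,\dots,q)$ and lower diagonal $(1,\dots,1,k)$. This is the matrix $T(k,r+2,k)$ of {\rm\cite{CKNV}}. If the first cell is a single vertex, such a partition defines a generalized $(r+1)$-gon, and then $r+1\in\{2,3,4,6\}$ by {\rm\cite{FH}}. With two vertices in the first cell, it occurs in a Ramanujan graph for all $k$ and $r$.
\end{remark}

\begin{corollary}\label{cor:main}
The following hold.
\begin{enumerate}
\item For $k\geq3$ and $n\geq4k$, we have $2\log_q(n/8)<D(k,n)<2\log_qn+2$.
\item For $k\geq12$ and $r\geq1$, we have $D\big(k,4(1+q+\dots+q^r)\big)=2r+2$.
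\end{enumerate}
\end{corollary}
\begin{proof}
Write $n_r=4(1+q+\dots+q^r)$. Then $n_1=4k$ and $n_r<4q^{r+1}/(q-1)\leq8q^r$.

(1): Let $r$ be the largest integer with $n_r\leq n$. Then $n<8q^{r+1}$, so $D(k,n)\geq2r+2>2\log_q(n/8)$. The upper bound follows from Theorem~\ref{thm:upper}.

(2): By Theorem~\ref{thm:upper}, a Ramanujan graph of diameter at least $2r+3$ has more than $\frac{4(q+1)}{3q+2}q^{r+1/2}$ vertices. This is at least $4q^{r+1}/(q-1)$ when $q^2-1\geq(3q+2)\sqrt q$, and the latter inequality holds for $q\geq11$.
\end{proof}

The same graphs show that the known estimate for the number of distant vertices (compare \cite{LP,S}) has the right order throughout its range.

\begin{corollary}
In a $k$-regular Ramanujan graph on $n$ vertices, at most $4n^2q^{2-t}$ vertices are at distance at least $t\geq2$ from a given vertex. In $G_r$, for every $t$ with $r+2\leq t\leq2r+2$, more than $\frac1{64}n^2q^{2-t}$ vertices are at distance at least $t$ from $u_+$.
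\end{corollary}
\begin{proof}
For $j\in\{t-1,t-2\}$, the vector $T_j(A/\rho)e_x$ vanishes on the vertices at distance at least $t$ from $x$. By \eqref{eq:cheb} and \eqref{eq:spec}, at most $4N^2q^{-j}$ of these vertices lie in the support of $\pi_{x,j}$. Using one value of $j$ in the non-bipartite case and both values in the bipartite case gives the first claim.

In $G_r$, there are at least $q^{2r+2-t}$ vertices of sign $-1$ at level $t-r-1$. By (a), they are at distance at least $t$ from $u_+$. The second claim follows because $n<8q^r$.
\end{proof}

\section{Other bounds on the eigenvalues}

We now allow nontrivial eigenvalues larger than $\rho$. Proposition~\ref{prop:c} gives further values of $\lambda$ at which the Chebyshev bound is sharp, and Proposition~\ref{prop:nonbip} treats non-bipartite graphs.

\begin{proposition}\label{prop:c}
Let $k=c(\ell+1)$ with integers $c\geq1$ and $\ell\geq2$, and let $\lambda=2\sqrt{c(k-c)}$. A bipartite $k$-regular graph with $\lambda_2\leq\lambda$ and diameter at least $2r+2$ has more than $\ell^r$ vertices. For every $r\geq1$, there is such a graph with $4c(1+\ell+\dots+\ell^r)$ vertices.
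\end{proposition}
\begin{proof}
Since $T_{2r}(k/\lambda)=\frac12(\ell^r+\ell^{-r})$, the first claim follows from Theorem~\ref{thm:lp} with $f=T_{2r}(z/\lambda)$ and $g=1$.

For the second claim, we modify the construction of Section~\ref{sec:main}. Take $S$ of size $k\times(k-c)$, and divide the vertices of $Z_1$ of each sign into blocks of size $c$. To obtain $H_{j+1}$, take an $\ell$-cover of $H_j$ as in Theorem~\ref{thm:hps}. For each block of $Z_j$, add a block of $c$ vertices of the same sign to $Z_{j+1}$, and join them to all $c\ell=k-c$ vertices in the fibers over the old block. At the end, add $c$ vertices of each sign to $H_r$, and join them to all vertices of $Z_r$ of that sign. The graph is $k$-regular and satisfies (a). Its order is $2c\ell^r+2k(1+\ell+\dots+\ell^{r-1})+2c$, as required.

Put $\tau=\lambda/2=c\sqrt\ell$, so that $\tau\geq\sqrt q$, and let
\[
Q_j(f)=\lambda\|f\|^2-\langle f,A_jf\rangle-\tau\|f|_{Z_j}\|^2 .
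\]
The case $j=1$ of Lemma~\ref{lem:form} holds as before, because $\|S\|^2\leq2\tau^2$. In the inductive step, $Q_{j+1}\geq0$ on $\mathcal N$ because $\lambda\geq\rho$. Let $f\in\mathcal N^\perp$ take the value $g(w)/\sqrt\ell$ on the fiber of $w$, and let $h=f|_{Z_{j+1}}$. The new edges form disjoint copies of $K_{c,k-c}$, which has spectral radius $\tau$. They contribute at most $\tau(\|g|_{Z_j}\|^2+\|h\|^2)$ to $\langle f,A_{j+1}f\rangle$, so $Q_{j+1}(f)\geq Q_j(g)$.

Finally, let a function on the whole graph restrict to $g$ on $H_r$ and to $h$ on the last $2c$ vertices. The last edges contribute at most
\[
2\sqrt{ck}\,\|g|_{Z_r}\|\,\|h\|\leq\tau\|g|_{Z_r}\|^2+(ck/\tau)\|h\|^2,
\]
and $ck/\tau\leq\lambda$ because $k\leq2(k-c)$. Hence $\lambda_2\leq\lambda$, as in the proof of Theorem~\ref{thm:main}.
\end{proof}

Theorem~\ref{thm:hps} bounds the spectrum on one side only, which is why the graphs above are bipartite. For non-bipartite graphs we attach trees to a given expander, a technique used for other purposes by Kahale \cite{K} and by Alon, Ganguly and Srivastava \cite{AGS}. We estimate the eigenvalues with the discrete form of the IMS localization formula \cite{CFKS}.

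\begin{proposition}\label{prop:nonbip}
For $k\geq3$ and $0<\varepsilon<k-\rho$, there are a constant $C$ and infinitely many $k$-regular graphs with $\max(\lambda_2,|\lambda_n|)\leq\rho+\varepsilon$ and diameter at least $2\log_qn-C$.
\end{proposition}
\begin{proof}
Fix an integer $L$ with $k\pi^2/(8L^2)\leq\varepsilon/2$. Implied constants may depend on $k$ and $L$. A random $k$-regular graph has $\max(\lambda_2,|\lambda_n|)\leq\rho+\varepsilon/2$ with probability tending to $1$ \cite{F}. It has girth greater than $2L$ with probability bounded away from $0$ \cite{B}. Hence graphs with both properties exist for every large even order.

For large $r$, take such a graph $H$ whose order is a sufficiently large constant multiple of $q^r$. Choose greedily $kq^{r-1}$ edges at pairwise distance at least $2L$, and let $W$ be the set of their ends. Take two rooted trees of depth $r$ in which all vertices of depth less than $r$ have degree $k$. Delete the chosen edges from $H$, and identify the $2kq^{r-1}$ leaves of the trees with the vertices of $W$. The resulting graph $G$ is $k$-regular and has $O(q^r)$ vertices. The two roots are at distance at least $2r$.

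For $x\in V(H)$, let $d(x)$ be the distance from $x$ to $W$ in $H$. Put $d(x)=0$ on the new vertices. Define
\[
\phi=\frac{\pi}{2L}\min(d,L),\qquad\alpha=\cos\phi,\qquad\beta=\sin\phi .
\]
The values of $\phi$ at adjacent vertices of $G$ differ by at most $\pi/(2L)$. Thus, for every function $f$,
\[
\langle f,Af\rangle-\langle\alpha f,A\alpha f\rangle-\langle\beta f,A\beta f\rangle
=\sum_{x,y}A_{xy}f(x)f(y)\big(1-\cos(\phi(x)-\phi(y))\big)
\]
has absolute value at most $\frac\varepsilon2\|f\|^2$.

The function $\alpha f$ is supported on $\{d<L\}$. In $H$, the vertices with $d<L$ induce a forest with one component for each chosen edge. After these edges are deleted, each component contains exactly one vertex of $W$. Hence $\{d<L\}$ induces a forest in $G$ as well, and $|\langle\alpha f,A\alpha f\rangle|\leq\rho\|\alpha f\|^2$.

The function $\beta f$ vanishes on $W$ and on the new vertices, so $\langle\beta f,A\beta f\rangle$ can be computed in $H$. It is always at least $-(\rho+\frac\varepsilon2)\|\beta f\|^2$. It is at most $(\rho+\frac\varepsilon2)\|\beta f\|^2$ under the single linear condition $\sum_x\beta(x)f(x)=0$. Since $\|\alpha f\|^2+\|\beta f\|^2=\|f\|^2$, we get $\lambda_n\geq-\rho-\varepsilon$ and $\lambda_2\leq\rho+\varepsilon$.
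\end{proof}

\section{Non-backtracking walks}\label{sec:walk}

The non-backtracking random walk is the Markov chain on directed edges that moves from $(a,b)$ to a uniformly chosen $(b,c)$ with $c\neq a$. Let $p_t$ be its distribution at time $t$ when it starts at $(x,y)$. Put $\bar p_t(a,b)=\pi_{y,t}(b)/k$. This is the uniform distribution on $kN$ directed edges, which are all the directed edges if $G$ is not bipartite. The total variation distance at time $t$ is $\Delta(t)=\frac12\|p_t-\bar p_t\|_1$.

\begin{theorem}\label{thm:cutoff}
For every $k$-regular Ramanujan graph, every starting edge and every $s>0$, the following hold.
\begin{enumerate}
\item If $t\leq\log_q(kN)-s$, then $\Delta(t)\geq1-q^{-s}$.
\item If $t\geq\log_q(kN)+s$, then $\Delta(t)\leq5(s+4)q^{-s/2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1): This is the usual counting bound: $p_t$ is supported on at most $q^t$ directed edges.

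(2): Let $R_j(z)=q^{j/2}U_j(z/\rho)$ for $j\geq0$, and let $R_j=0$ for $j<0$. For $j\geq0$ we have
\[
R_{j+1}=zR_j-qR_{j-1},\quad R_j=F_j+F_{j-2}+\cdots,\quad R_j(k)=1+q+\dots+q^j\leq2q^j .
\]
Put $m=\lceil s/2\rceil$ and $f=R_j-q^mR_{j-2m}$. Then $|f|\leq2mq^{j/2}$ on $[-\rho,\rho]$. For $j\geq2m$, this follows from $U_j-U_{j-2m}=2\sum_{i=0}^{m-1}T_{j-2i}$. For $j<2m$, it follows from $|U_j|\leq j+1$ on $[-1,1]$. Moreover, $R_j-f$ is a nonnegative combination of the $F_i$, and its value at $k$ is at most $2q^{j-m}$. By Theorem~\ref{thm:lp1}, every vertex $w$ satisfies
\begin{equation}\label{eq:R}
q^{-j}\|R_j(A)e_w-R_j(k)\pi_{w,j}\|_1\leq2m\sqrt{N/q^j}+4q^{-m}.
\end{equation}

Let $h_j(b)=\sum_ap_j(a,b)$ be the distribution of the head of the walk. By the definition of the chain,
\begin{equation}\label{eq:step}
q\,p_{j+1}(b,c)=h_j(b)-p_j(c,b).
\end{equation}
Summing over the neighbors $b$ of $c$ gives $qh_{j+1}=Ah_j-h_{j-1}$, where $h_{-1}=e_x$ and $h_0=e_y$. Therefore $q^jh_j=R_j(A)e_y-R_{j-1}(A)e_x$ for $j\geq0$. Since $R_j(k)-R_{j-1}(k)=q^j$ and $\pi_{x,j-1}=\pi_{y,j}$, inequality \eqref{eq:R} yields
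\begin{equation}\label{eq:h}
\|h_j-\pi_{y,j}\|_1\leq2m(1+q^{-1/2})\sqrt{N/q^j}+4(1+q^{-1})q^{-m}.
\end{equation}

Equation \eqref{eq:step} remains true with $\bar p_{j+1}$, $\pi_{y,j}$, $\bar p_j$ in place of $p_{j+1}$, $h_j$, $p_j$. Subtracting, we find
\[
\|p_{j+1}-\bar p_{j+1}\|_1\leq\frac kq\|h_j-\pi_{y,j}\|_1+\frac1q\|p_j-\bar p_j\|_1 .
\]
We iterate this inequality, and then use \eqref{eq:h} and $N\leq q^{t-1-s}$:
\begin{align*}
2\Delta(t)&\leq\frac kq\sum_{i=0}^{t-1}q^{-i}\|h_{t-1-i}-\pi_{y,t-1-i}\|_1+2q^{-t}\\
&\leq\frac kq\left(2m\,\frac{\sqrt q+1}{\sqrt q-1}\,q^{-s/2}+4\,\frac{q+1}{q-1}\,q^{-m}\right)+2q^{-t}\\
&\leq18mq^{-s/2}+18q^{-m}+2q^{-t}.
\end{align*}
The last step uses $q\geq2$. As $s/2\leq m\leq s/2+1$ and $t\geq s$, we conclude that $2\Delta(t)\leq(9s+38)q^{-s/2}$.
\end{proof}

\begin{remark}
Taking $f=R_j$ would replace $2m$ by $j+1$ in \eqref{eq:R}, and would give a window of order $\log\log n$. The nonnegativity of the matrices $F_i(A)$ is what allows us to subtract $q^mR_{j-2m}$ at small cost.
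\end{remark}

\section{Final remarks}

Several questions remain open.

\begin{problem}
Are there non-bipartite $k$-regular Ramanujan graphs of diameter $(2-o(1))\log_qn$?
\end{problem}
By Proposition~\ref{prop:nonbip}, a proof that there are none would have to distinguish between the eigenvalue bounds $\rho$ and $\rho+o(1)$.

\begin{problem}
How large can the diameter of a vertex-transitive Ramanujan graph be?
\end{problem}
Our construction singles out two vertices. It says nothing about Cayley graphs, and in particular nothing about the diameter of the graphs of \cite{LPS}.

\begin{problem}
Determine the least order of a $k$-regular Ramanujan graph of diameter at least $2r+2$.
\end{problem}
For $k\geq5$, Theorems~\ref{thm:upper} and~\ref{thm:main} place it between $\frac43q^r$ and $\frac{4q}{q-1}q^r$.

\begin{problem}
Given $k\geq3$ and $\rho<\lambda<k$, find the largest asymptotic ratio of the diameter to $\log n$ among $k$-regular graphs whose nontrivial eigenvalues lie in $[-\lambda,\lambda]$.
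\end{problem}
Theorem~\ref{thm:lp} and Proposition~\ref{prop:c} show that the answer is $2/\log(k/c-1)$ when $\lambda=2\sqrt{c(k-c)}$ for a divisor $c\leq k/3$ of $k$.

\end{document}
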